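# Power-law criticality of the planar random-bond Potts model at large $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove box-crossing estimates and power-law decay of correlations for the self-dual Potts model on $\mathbb Z^2$ with Bernoulli couplings, for all large $q$ and arbitrarily weak disorder.

## §0. Summary

Consider the $q$-state Potts ferromagnet on the square lattice with independent couplings, equal to $J_1$ or $J_2$ with probability $\frac12$, where $0<J_1<J_2$. We work at the self-dual temperature [K-D], defined by $(e^{\beta J_1}-1)(e^{\beta J_2}-1)=q$. We show that there are absolute constants $q_0,\alpha,\alpha'>0$ such that for $q\ge q_0$ and $|x-y|$ large,
$$|x-y|^{-\alpha'}\le \mathbb E\Big[\langle\delta_{\sigma_x,\sigma_y}\rangle-\frac1q\Big]\le |x-y|^{-\alpha}.\tag{0.1}$$
This follows from a box-crossing estimate for the averaged random-cluster measure that is uniform in the boundary conditions (Theorems 1 and 2).

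Without disorder, such estimates hold for $1\le q\le4$ [D-S-T], while for $q>4$ the transition is of first order [LMMRS], [DGHMT]. Disorder is predicted to turn this transition into a critical point with power laws, however large $q$ is [H-B], [C-J], [J-P].

Aizenman and Wehr [A-W] proved that disorder removes the latent heat. Chayes and Shtengel [C-S] deduced that at the self-dual point the magnetization vanishes and correlations obey a power-law lower bound. The quantitative form of [A-W] for general systems, in [D-H-P], gives a negative power of $\log\log L$. A recent preprint [R] concerns the length at which rounding sets in; we have not had access to its text. To our knowledge, the upper bound in (0.1) was not known for any $q>4$.

Much more is known for the random field Ising model [A-P], [D-X], [A-H-P], [D-W]. The decay estimates there use a local Markov property that the random-cluster model lacks.

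Our starting point is Bourgain's treatment of the Anderson–Bernoulli model [Bo]. By Sperner's lemma, a monotone function of $n$ signs, whose influences exceed $a$ off small exceptional sets, spreads over a range $a\sqrt n$. He feeds this into an induction on scales. We prove a version in which the signs are replaced by blocks, and whose conclusion has the same form as its hypothesis. We apply it to the free energy difference between wired and free boundary conditions. The main work is to show that, on scales where the two phases appear to coexist, the ratio of the surface tension to this spread keeps returning below an absolute constant.

Throughout, $c$ and $C$ denote positive absolute constants.

## §1. An inequality on products of Boolean cubes

Let $\Omega$ be a Boolean cube with its uniform measure. A *lift* of $\Omega$ is a random pair $x\le x'$ such that $x$ is uniform and $x'$ has density at most $2$. We use two constructions.

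(a) If $g$ is an increasing probability density, there is a pair $x\le y$ with $x$ uniform and $y$ of density $g$. This follows from the theorems of Harris and Strassen.

(b) Let $x\le y$, with $x$ uniform and $y$ of any density $g$. Put $x'=y$ with probability $\min(1,1/g(y))$, and $x'=x$ otherwise. This is a lift, and $\mathbb P(x'\ne y)\le\|g-1\|_2$.

**Lemma 1.** *Let $\Omega=\Omega_0\times\dots\times\Omega_n$. For $1\le j\le n$, let $(x_j,x'_j)$ be independent lifts of $\Omega_j$, and let $G_j$ be an event of probability at least $\gamma$ determined by $(x_j,x_j')$. Assume $n\ge C\gamma^{-2}$. Then there is a lift $(x,y)$ of $\Omega$, acting only on $\Omega_1\times\dots\times\Omega_n$, with the following property.*

*Let $f$ be increasing, and let $E_j,E_j'\subset\Omega$ have measure at most $c\gamma^2$. Suppose that replacing $x_j$ by $x_j'$ increases $f$ by at least $a$ whenever $G_j$ holds, the initial point is not in $E_j$, and the final point is not in $E'_j$. Then*
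$$\mathbb P\big(f(y)-f(x)\ge c\gamma a\sqrt n\big)\ge\tfrac12.\tag{1.1}$$

*Proof.* Select each $j\ge1$ independently with probability $t=1/(20\sqrt n)$, and replace the selected coordinates in order.

Conditionally on $j$ being selected, the points before and after step $j$ have densities of $L^2$ norm at most $2(1+t^2)^{n/2}\le3$. By Cauchy–Schwarz, they fall in $E_j$ or $E_j'$ with probability at most $\gamma/100$. So with probability at least $0.96$, at most $nt\gamma/4$ selected steps are exceptional.

Since $nt\gamma$ is large, with probability at least $0.9$ there are $nt\gamma/2$ or more selected indices for which $G_j$ holds. When both events occur, $f$ gains at least $nt\gamma a/4$.

The final density satisfies $\|g-1\|_2^2\le(1+t^2)^n-1<0.01$. Apply (b). ∎

By (1.1), no interval shorter than $c\gamma a\sqrt n$ carries more than $5/6$ of the law of $f$. This is the analogue of [Bo, Lemma 1]. The use of couplings to bound fluctuations from below is as in [Ch].

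## §2. Application to the random-bond Potts model

Write $e^{\beta J_e}-1=\sqrt q\,e^{h_e}$. Self-duality means that the $h_e$ are independent and uniform in $\{\varepsilon,-\varepsilon\}$ for some $\varepsilon>0$.

For a finite edge set $U$, let $\phi^\xi_U$ be the random-cluster measure with weights
$$q^{k(\omega)}\prod_{e\in U}(\sqrt q\,e^{h_e})^{\omega_e},\qquad \omega=\xi\text{ off }U,$$
where $k$ counts clusters touching $U$. Let $Z_U^\xi$ be its partition function. The cases $\xi=1$ and $\xi=0$ are the wired and free measures. Here $q$ need not be an integer. We use FKG, comparison of boundary conditions and planar duality freely (see [G]).

Identify edges with their midpoints, and place the origin at a midpoint. Let $\Lambda_s(w)$ be the set of edges in $w+[-s,s]^2$, and put $\Lambda_s=\Lambda_s(0)$. Distances are in the sup norm. Duality followed by a quarter turn about $w\in\mathbb Z^2$ preserves $\Lambda_s(w)$ and the law of $h$, and exchanges wired and free.

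A *scale* is a power of two, at least $8$. Sums over $\rho$ run over scales.

Let $\mathcal A(s)$ be the event that an open path joins $\Lambda_s$ to the complement of $\Lambda_{2s}$, and let $\mathcal A^*(s)$ be the same event for dual paths. Our goal is a lower bound on
$$u(s)=\mathbb E\,\phi^0_{\Lambda_{32s}}(\mathcal A(s))=\mathbb E\,\phi^1_{\Lambda_{32s}}(\mathcal A^*(s)).$$

Put $F_U=\log(Z^1_U/Z^0_U)$. Then $\partial F_U/\partial h_e=\phi^1_U(\omega_e)-\phi^0_U(\omega_e)$, which is nonnegative and decreases as $U$ grows. For $h\le h'$, write $D_U=F_U(h')-F_U(h)$. If $h=h'$ off $V\subset U$, then
$$0\le D_U\le D_V.\tag{2.1}$$
Freezing the edges of $B\subset U$ to a configuration $\eta$, by sending their fields to $\pm\infty$, changes $F_U$ by
$$\log\frac{\phi^1_U(\omega_B=\eta)}{\phi^0_U(\omega_B=\eta)}.\tag{2.2}$$

Let $B\subset V\subset U$, with $B$ connected and $V$ simply connected. Let $\mathcal O$ be the event that an open circuit in $V$ surrounds $B$. Conditioning on the outermost such circuit gives
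$$\phi^\xi_U(W\mid\mathcal O)\ge\phi^1_V(W)\tag{2.3}$$
for increasing $W$ depending only on $B$. The dual statement also holds.

**Lemma 2.** *For scales $m\le R/4$,*
$$\mathbb E\,\phi^1_{\Lambda_R}(\mathcal A^*(m))\le\sum_{m\le\rho\le R}u(\rho).\tag{2.4}$$
*If $h\le h'$ agree off $\Lambda_{\rho/2}$, then*
$$D_{\Lambda_{8\rho}}\ge D_{\Lambda_{4\rho}}+\log\phi^1_{\Lambda_{8\rho},h}(\mathcal A^*(\rho)^c)+\log\phi^0_{\Lambda_{8\rho},h'}(\mathcal A(\rho)^c).\tag{2.5}$$

*Proof.* Off $\mathcal A^*(\rho)$, an open circuit in $\Lambda_{4\rho}$ surrounds $\Lambda_{\rho/2}$. For $\rho\ge8m$, (2.3) therefore gives
$$\phi^1_{\Lambda_{8\rho}}(\mathcal A^*(m))\le\phi^1_{\Lambda_{4\rho}}(\mathcal A^*(m))+\phi^1_{\Lambda_{8\rho}}(\mathcal A^*(\rho)).$$
Summing over $\rho$ proves (2.4).

For (2.5), put $W=\exp\sum(h'_e-h_e)\omega_e$. Then $e^{D_U}=\phi^1_{U,h}(W)\,\phi^0_{U,h'}(1/W)$. Apply (2.3) to the first factor and its dual to the second. ∎

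We say that $\mathrm{Res}(s,a,\gamma)$ holds if there is a lift $(h,h')$ of the field on $\Lambda_{8s}$, with $h=h'$ off $\Lambda_s$, such that
$$\mathbb P(D_{\Lambda_{8s}}\ge a)\ge\gamma .$$

**Lemma 3.** *Assume $\mathrm{Res}(s,a,\gamma)$ with $a\ge1$. Let $L$ be a scale with $\sum_{s<\rho\le L}u(\rho)\le c_1\gamma^2$, where $c_1$ is a small absolute constant. Given $n\ge C\gamma^{-2}$ disjoint translates of $\Lambda_{8s}$, there is a lift of the field on their union such that*
$$\mathbb P(D_U\ge c\gamma a\sqrt n)\ge\tfrac12$$
*for every $U$ of diameter at most $L$ that contains them. In particular, $\mathrm{Res}(Ms,c\gamma Ma,\frac12)$ holds if $M\ge C/\gamma$ and $16Ms\le L$.*

*Proof.* Let $w_j$ be the centres. Let $E_j$ be the set of fields for which
$$\sum_{s<\rho\le L}\phi^1_{\Lambda_{8\rho}(w_j)}(w_j+\mathcal A^*(\rho))>\tfrac18,$$
and define $E'_j$ dually. These sets have measure at most $8c_1\gamma^2$.

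Off them, (2.5) and (2.1) show that a gain of $a$ in $\Lambda_{8s}(w_j)$ yields a gain of at least $a-\frac12\ge a/2$ in $U$. Apply Lemma 1 to $F_U$. ∎

## §3. Surface tension

Define
$$X(m,R)=-\log\phi^0_{\Lambda_R}(\mathcal A^*(m)^c),\qquad X(s)=X(s,256s).$$
These variables decrease in $h$ and in $R$. Write $X_w$ for translates, and $Y_w$ for the dual variables, which have the same law.

A finite set $W\subset\mathbb Z^2$ is a *cut* at scale $m$ between two regions if every path joining them meets $\Lambda_m(w)$ and leaves $\Lambda_{2m}(w)$ for some $w\in W$. If $U$ contains all the boxes $\Lambda_R(w)$, FKG gives
$$-\log\phi_U^0(\text{no dual path joins the regions})\le\sum_{w\in W}X_w(m,R).\tag{3.1}$$

Following [A-W] and [A-P], let $T_U(B)$ be the oscillation of $F_U$ as the field on $B$ ranges over all real values. Take $U$ simply connected and $B$ connected. Let $G_U(B)$ be the increase of $F_U$ when $B$ is frozen open.

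The ratio in (2.2) is largest when $\eta\equiv1$. Together with (2.3), this gives, for any event $\mathcal E$ depending only on $B$,
$$\log\frac{\phi^1_U(\mathcal E)}{\phi^0_U(\mathcal E)}\le G_U(B)\le-\log\phi_U^0(\text{an open circuit surrounds }B).\tag{3.2}$$
Sending the field on $B$ to $-\infty$, we also get
$$G_U(B)\le T_U(B)\le-\log\phi^0_{U\setminus B}(\text{an open circuit surrounds }B).\tag{3.3}$$
Thus $T_U(B)\le\sum_WX_w$ for any cut whose boxes lie in $U\setminus B$. By duality, also $T_U(B)\le\sum_WY_w$.

We quote the theorem of Köhler-Schindler and Tassion [K-T, Theorem 1]. Consider a positively associated bond percolation that is invariant under the symmetries of $\mathbb Z^2$. If $[-n,n]\times[-16n,16n]$ is crossed the short way with probability $x$, then it is crossed the long way with probability at least $\psi(x)$, for a universal homeomorphism $\psi$. We use the quantitative form given by their proof. There $\psi$ arises from a bounded number of applications of FKG and the square-root trick, so that $\psi(x)\ge(x/C)^C$.

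**Lemma 4.** $\ \mathbb E\,e^{-X(s,96s)}\ge(u(s)/C)^C$.

*Proof.* Give each edge independent rate-one Poisson processes of up-marks and down-marks, with uniform labels. Let $p$ be the conditional probability that the edge is open, given the others. An up-mark opens the edge if its label is below $p$. A down-mark closes it if its label is below $1-p$.

Running from time $-\infty$ produces samples $\omega^U$ of all the measures $\phi_U^0$. They increase with $U$, with $h$ and with the up-marks, and they decrease with the down-marks.

Put $\omega_e=\omega_e^{\Lambda_{64s}(e)}$. Averaged over $h$, this process is invariant, and it is positively associated by Harris's inequality. On $\Lambda_{32s}$ it lies between $\omega^{\Lambda_{32s}}$ and $\omega^{\Lambda_{96s}}$.

The event $\mathcal A(s)$ forces a short crossing of one of four rectangles with $n=s/4$. Long crossings of all four exclude $\mathcal A^*(s)$. So the left side is at least $\psi(u(s)/4)^4$. ∎

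Fix a small absolute constant $\kappa<10^{-4}$. We say that $\mathrm{Ten}(s,t)$ holds if $\mathbb P(X(s)>t)\le\kappa$.

**Lemma 5.** *If $\mathrm{Ten}(s,t)$ holds and $M\ge C$, then*
$$\mathbb P\big(X(Ms,3Ms)>CMt\big)\le e^{-cM}.$$
*In particular, $\mathrm{Ten}(Ms,CMt)$ holds.*

*Proof.* Call $w\in s\mathbb Z^2$ good if $X_w(s)\le t$. These events have bounded range of dependence. Consider chains of neighbouring sites, diagonals included, that cross the ring $\frac54Ms\le|w|\le\frac74Ms$. For small $\kappa$, the Peierls bound shows that with probability at least $1-e^{-cM}$, every such chain contains at least $M/4$ good sites.

Let $d(w)$ be the least number of good sites on a chain from the inner side to $w$. The sets $\{w\text{ good}:d(w)=j\}$, $1\le j\le M/4$, are disjoint cuts. One of them has at most $CM$ elements. Apply (3.1). ∎

**Lemma 6.** *If $\mathrm{Ten}(s,t)$ holds, then $t\ge c\log q$.*

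*Proof.* Let $U=\Lambda_{1000s}$. Let $\xi$ be open on the two rectangles
$$P_\pm=\{1000s<\pm x\le2000s,\ |y|\le500s\}$$
and closed elsewhere. Obtain $\xi'$ by also opening a path that joins them outside $\Lambda_{1500s}$.

Let $\mathcal H$ be the event that $P_+$ and $P_-$ are joined through $U$. Then $\phi_U^{\xi'}$ is $\phi_U^\xi$ reweighted by $q^{1_{\mathcal H}}$. Hence
$$\phi^\xi_U(\mathcal H)\,\phi^{\xi'}_U(\mathcal H^c)\le1/q .$$
By FKG and monotonicity, the first factor is at least $\exp(-\sum X_w(s))$, summed over $w=(js,0)$ with $|j|\le1100$. The second is at least $\exp(-\sum Y_w(s))$, summed over $w=(0,js)$ in the same range. With positive probability, all these terms are at most $t$. ∎

## §4. Balanced scales

Put $\gamma_0=10^{-4}\kappa$ and $c_0=c_1\gamma_0^2$. For $A\ge1$, call a scale $s$ *$A$-balanced* if, for some $a\ge1$, both $\mathrm{Res}(s,a,\gamma_0)$ and $\mathrm{Ten}(s,Aa)$ hold.

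We first show that coexistence cannot last long after a balanced scale. The construction adapts the shrinking domains of Ding and Wirth [D-W], with rectangular steps as in [Bi].

**Lemma 7.** *If $s$ is $A$-balanced, then $\sum_{1\le j\le CA^2}u(2^js)>c_0$.*

*Proof.* Let $K$ be a large multiple of $A^2$, and put $s'=2^Ks$. Let $L$ be the least scale exceeding $100K16^Ks'$. Suppose that $\sum_{s<\rho\le L}u(\rho)\le c_0$.

*Construction.* We build a step function $f$ on $[0,L]$, initially zero, together with the domain $Q=\{0\le x\le L,\ f(x)<y\le L\}$. For $k=1,\dots,K$, divide $[0,L]$ into intervals $I$ of length $\ell_k=16^{-k}L$, and treat them in turn. The current $f$ is constant on $I$. The test rectangle of $I$ is
$$(\text{middle half of }I)\times\Big[f+\frac{\ell_k}{4K},\ f+\frac{\ell_k}{2K}\Big].$$
It contains $c\ell_k^2/(Ks^2)$ disjoint translates of $\Lambda_{8s}$. Take the lift from Lemma 3, let $g\le2$ be the density of its upper field, and toss a fair coin.

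- On heads, sample this lift as $(\tilde h,h)$ on the rectangle, and keep the rectangle.
- On tails, sample $h$ there with density $2-g$, and add $\ell_k/K$ to $f$ on $I$. This removes the rectangle from $Q$.

Later levels add at most $\ell_k/(15K)$ to $f$. So the test rectangles are disjoint, and the kept ones lie at distance more than $10s'$ from the complement of the final domain $Q_*$. Complete $h$ uniformly elsewhere. Each rectangle received the uniform law, so $h$ is uniform.

*Lower bound.* Number the steps by $i$, and let $Q_i$ be the domain after step $i$. Let $h^i$ be $h$ with $\tilde h$ substituted on the rectangles kept in the first $i$ steps. Let $h^*$ be the last of these fields. By (2.1),
$$F_{Q_*}(h)-F_{Q_*}(h^*)\ge\sum_i\big[F_{Q_i}(h^{i-1})-F_{Q_i}(h^i)\big].\tag{4.1}$$

Condition on the first $i$ coins, the last being heads. On $Q_i$, the pair $(h^i,h^{i-1})$ is then exactly the lift of Lemma 3 in a uniform environment. So the $i$-th term, which is nonnegative, is at least $a_i=ca\ell_k/(s\sqrt K)$ with probability at least $\frac14$.

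Truncate each term at $a_i$. The truncated sum is at most $\sum a_i$ and has mean at least $\frac14\sum a_i$. Hence, with probability at least $\frac17$, the right side of (4.1) is at least
$$\tfrac18\sum a_i=c\sqrt K\,aL/s.$$

*Upper bound.* Let $B$ be the part of $Q_*$ at distance more than $10s'$ from its complement. This set is connected, and the left side of (4.1) is at most $T_{Q_*}(B)$.

The perimeter of $Q_*$ is at most $6L$. So the points of $s'\mathbb Z^2$ at distance between $4s'$ and $6s'$ from its complement form a cut of size at most $CL/s'$. By Lemma 5, outside probability $C(L/s')^2e^{-c2^K}<\frac1{10}$, every grid point in $[0,L]^2$ satisfies $X_w(s',3s')\le C2^KAa$. Then (3.3) gives $T_{Q_*}(B)\le CAaL/s$.

The two bounds force $\sqrt K\le CA$, a contradiction. ∎

The next lemma exploits a scale at which $u$ is small, but only polynomially so.

**Lemma 8.** *Let $N\ge C$ be a power of two. Assume $\mathrm{Ten}(s,t)$ with $t\ge2N^{10}$, and*
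$$u(N^{11}s)\ge N^{-200},\qquad u(\rho)\le N^{-30}\quad(s\le\rho\le N^{13}s).$$
*Then either $\mathrm{Ten}(N^{11}s,N^8t)$ holds, or $N^{12}s$ is $CN^{20}$-balanced.*

*Proof.* Put $L=N^{11}s$, $s_1=Ns$ and $T=T_{\Lambda_{256L}}(\Lambda_{4L})$. Take a cut at scale $L$ along $|w|=128L$. Lemma 4, (3.3) and Harris's inequality give $\mathbb Ee^{-T}\ge N^{-C}$. Hence
$$\mathbb P(T\le C\log N)\ge N^{-C}.\tag{4.2}$$

*Dependence on one cell.* Partition $\Lambda_{256L}\setminus\Lambda_{4L}$ into at most $CN^{20}$ cells by a grid of mesh $2s_1$. For the cell centred at $w$, put $V=\Lambda_{8s_1}(w)$ and
$$b_w=\sum_{w'\in s_1\mathbb Z^2,\ |w'-w|=5s_1}(X_{w'}+Y_{w'})(s_1,3s_1).$$
This depends only on the field in $V$ outside the cell. By Lemma 5, with $t_1=CNt$,
$$\mathbb P(b_w>t_1)\le Ce^{-cN}.\tag{4.3}$$

Up to a constant, $T=\log\big(Z^{11}Z^{00}/(Z^{10}Z^{01})\big)$. The indices give the frozen states of the two components of the complement of the annulus.

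The box $V$ meets at most one of these components. Write $T=g_1-g_0$, where $g_i$ is the log-ratio in which that component is frozen to $i$ and the other changes from closed to open. By comparison of boundary conditions, both $g_i$ and $F_V-g_i$ increase with the field in the cell. Here $F_V$ is computed with any frozen edges of $V$ in place.

Freezing edges open decreases the $X_{w'}$, and freezing them closed decreases the $Y_{w'}$. By (3.3) and its dual, $T$ therefore oscillates by at most $2b_w$ as the field in the cell varies.

Call the cell interior if $V$ lies in the annulus. At most $CN^{10}$ cells are not interior. Let $\mathrm{Var}_w$ denote the variance in the field of the cell alone. For interior cells, Harris's inequality gives $\mathrm{Var}_w\,g_i\le\mathrm{Var}_wF_V$. Hence
$$\mathrm{Var}_wT\le4\,\mathrm{Var}_wF_V.\tag{4.4}$$
Put $v=\mathbb E[\mathrm{Var}_wF_V;\ b_w\le t_1]$ for an interior cell.

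*Case 1: $v\ge N^{-10}t_1^2$.* On $\{b_w\le t_1\}$, give the cell the conditional density $1+(F_V-\mathbb E_wF_V)/t_1$. It is increasing and takes values in $[0,2]$. By §1(a), we get a lift with $0\le D_V\le t_1$ and $\mathbb ED_V=v/t_1$.

Thus $\mathrm{Res}(s_1,\gamma t_1,\gamma)$ holds with $\gamma=\frac12N^{-10}$. Lemma 3 with $M=N^{11}$ gives $\mathrm{Res}(N^{12}s,cN^{-8}t,\frac12)$. Lemma 5 gives $\mathrm{Ten}(N^{12}s,CN^{12}t)$. This is the second alternative.

*Case 2: $v<N^{-10}t_1^2$.* Put $\hat T=\min(T,N^{20}t)$. Truncation increases neither oscillations nor variances. By (4.3) and (4.4), $\mathrm{Var}_w\hat T\le v_w$, where $v_w$ depends only on the field in $V$ and
$$\sum_w\mathbb Ev_w\le CN^{10}t_1^2,\qquad\|v_w\|_{p}\le C_pt_1^2\quad(p<\infty).$$

Reveal the cells in order, and let $d_w$ be the martingale differences of $\hat T$. Then $\|d_w\|_p\le C_pt_1$. The conditional variance of $d_w$ is at most $\mathbb E[v_w\mid\text{earlier cells}]$. These last variables split into boundedly many independent families. Rosenthal's inequality bounds the $L^{p/2}$ norm of their sum by $C_pN^{10}t_1^2$ for $p\ge4$. The martingale Rosenthal inequality [Bu] then gives
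$$\|\hat T-\mathbb E\hat T\|_p\le C_p\big(N^5+N^{20/p}\big)t_1\le C_pN^6t .$$

So $|\hat T-\mathbb E\hat T|>N^7t$ has probability at most $C_pN^{-p}$. Fix $p$ larger than the exponent in (4.2). It follows that $\mathbb E\hat T\le2N^7t$, and hence $\mathbb P(T>3N^7t)\le\kappa/2$.

Finally, (3.2) and (3.3) give
$$X(L)\le T-\log\phi^1_{\Lambda_{256L}}(\mathcal A^*(L)^c).$$
With (2.4), this yields the first alternative. ∎

From now on, $\delta$ is a sufficiently small absolute constant. The constants $c,C$ in Lemmas 9–11 do not depend on it.

**Lemma 9.** *Let $r$ be $A$-balanced with $A\ge C$. Then there is a scale in $(r,2^{CA^2}r]$ which either has $u\ge\delta$ or is $A/2$-balanced.*

*Proof.* Write $u_i=u(2^ir)$, and suppose $u_i<\delta$ throughout the range. We have $\sum_i\min(\delta,i^{-2})\le3\sqrt\delta<c_0$. By Lemma 7, there is a first $j\le CA^2$ with $u_j>j^{-2}$, and necessarily $j>\delta^{-1/2}$.

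Start at $k=j$. If some $i$ with $k<i\le k+\log_2(1/u_k)$ has $u_i>\sqrt{u_k}$, move $k$ to the first such $i$, and repeat. Each move at least halves $\log(1/u_k)$. The process therefore stops at some $k\le j+4\log_2j$. With $\eta=u_k$, we have $j^{-2}<\eta<\delta$ and
$$u_i\le\sqrt\eta\quad\text{for }|i-k|\le\log_2(1/\eta),\qquad\sum_{1\le i\le k+4}u_i\le C\delta^{1/3}<c_0.$$

Let $N$ be the least power of two that is at least $\eta^{-1/200}$. Put $L=2^kr$ and $s=N^{-11}L$. Then $s/r\ge2N^{10}$.

Let $a$ witness that $r$ is balanced. Lemma 5 gives $\mathrm{Ten}(s,t)$ with $t=CAas/r$, so Lemma 8 applies. Also, Lemma 3 gives $\mathrm{Res}(L,caL/r,\frac12)$.

In the first alternative of Lemma 8, the ratio of tension to response at $L$ is at most $CN^{-3}A\le A/2$. In the second, $CN^{20}\le Cj^{1/5}\le CA^{2/5}\le A/2$. ∎

It remains to find a balanced scale whenever $u$ drops below $\delta$.

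**Lemma 10.** *Let $q\ge q_0$ and $u(r)\ge\delta$. Then there is a scale in $(r,\delta^{-C}r]$ which either has $u\ge\delta$ or is $\delta^{-C}$-balanced.*

*Proof.* Suppose $u<\delta$ throughout the range. The sum of $u$ over it is at most $C\delta\log(1/\delta)<c_0$.

Let $h\le h'$, and let $U$ be a box with $\Lambda_R\subset U\subset\Lambda_{R'}$. The function $F_U+G_U(\Lambda_{m/2})$ increases with the field. Use the lower bound of (3.2) at $h$ and the upper bound at $h'$. This gives
$$D_U\ge X(m/8,R')(h)-X(m,R)(h')-\log2\tag{4.5}$$
whenever $\phi^1_{\Lambda_{R'},h}(\mathcal A^*(m/8))\le\frac12$. By (2.4), this condition fails with probability at most $\gamma_0$ in every application below.

Put $m_0=2^{10}r$. By Lemma 4, (3.1) and Harris's inequality, the increasing event $\{X(m_0,3m_0)\le t_0\}$ has probability $p\ge\delta^C$, where $t_0=C\log(1/\delta)$.

Fix $t\ge t_0$. Suppose that $\mathrm{Res}(\cdot,t,\gamma_0)$ fails at each of the scales $R_0$ and $R$ that occur in the next two steps.

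*First step.* Choose a scale $R_0$ of order $Cm_0/\sqrt p$ such that $\Lambda_{R_0}$ contains at least $100/p$ disjoint translates of $\Lambda_{3m_0}$. Pick one uniformly. By §1(a), raise its field to the law conditioned on the translate of the above event. The resulting density satisfies $\|g-1\|_2\le\frac1{10}$, so §1(b) turns this into a lift at a loss of $\frac1{10}$.

By (4.5) and the failure of $\mathrm{Res}(R_0,t,\gamma_0)$,
$$\mathbb P\big(X(m_0/8,16R_0)\le3t\big)\ge\tfrac12 .$$

*Iteration.* Suppose $\mathbb P(X(m,R)\le\tau)\ge\frac12$, with $\tau\ge t$ and $R>256m$. Conditioning on this increasing event gives a lift on $\Lambda_R$. By (4.5) and the failure of $\mathrm{Res}(R,t,\gamma_0)$,
$$\mathbb P\big(X(m/8,8R)>3\tau\big)\le2\gamma_0.$$
A cut at scale $m/8$ along $|w|=48m$ has $3072$ points. So (3.1) gives
$$\mathbb P\big(X(32m,16R)>10^4\tau\big)\le10^4\gamma_0=\kappa .$$
The ratio $R/m$ has been halved. After at most $C\log(1/\delta)$ iterations, it equals $256$. We obtain $\mathrm{Ten}(m_*,Ht)$, where $m_*/r$ and $H$ are at most $\delta^{-C}$ and do not depend on $t$.

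*Conclusion.* Take $q_0$ so large that, by Lemma 6, $\mathrm{Ten}(m_*,Ht_0)$ fails. Choose $t\ge t_0$ such that $\mathrm{Ten}(m_*,Ht)$ fails and $\mathrm{Ten}(m_*,2Ht)$ holds. Then $\mathrm{Res}(R,t,\gamma_0)$ must hold at one of the scales used. Lemmas 3 and 5 carry these two properties to a common scale, a constant multiple of the largest one used. That scale is $\delta^{-C}$-balanced. ∎

**Lemma 11.** *For $q\ge q_0$ and every $\varepsilon>0$, some scale either has $u\ge\delta$ or is $A$-balanced for a finite $A$.*

*Proof.* Let $s$ be the least scale above $C\max(1,1/\varepsilon)$. Put $\pi=\mathbb E\,\phi^0_{\Lambda_{32s}(e)}(\omega_e)$, which does not depend on $e$. Let $c_2$ be a small absolute constant.

Suppose $\pi\le c_2$. Apply Lemma 1 to the individual edges of $\Lambda_s$, with $h'_e=\varepsilon$ and $G_e=\{h_e=-\varepsilon\}$. Raising $h_e$ increases $F_{\Lambda_{8s}}$ by at least $\varepsilon$, provided $\phi^1_{\Lambda_{8s}}(\omega_e)\ge\frac34$ before and $\phi^0_{\Lambda_{8s}}(\omega_e)\le\frac14$ after. The exceptional sets have measure at most $4c_2$. So $\mathrm{Res}(s,c\varepsilon s,\frac12)$ holds, with $c\varepsilon s\ge1$. Since $X(s)$ is finite, $s$ is balanced.

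Suppose $\pi>c_2$ and $\varepsilon\ge1$. Then $s$ is an absolute constant. Opening a straight path gives $u(2s)\ge c_2^{Cs}\ge\delta$, by FKG.

Finally, let $\varepsilon<1$. Let $\phi$ be the free measure on $\Lambda_{32s}(e)$ with $h=0$. Jensen's inequality, applied to the normalization, gives
$$\pi\le\mathbb E\,\phi\Big(\omega_e\exp\sum_fh_f\big(\omega_f-\phi(\omega_f)\big)\Big)\le e^{C\varepsilon^2s^2}\phi(\omega_e)\le C\phi(\omega_e).$$
The edge density of the free self-dual measure without disorder tends to $0$ as $q\to\infty$ [LMMRS]. So $\pi\le c_2$ for $q\ge q_0$. ∎

## §5. Crossing probabilities and correlations

Let $q\ge q_0$. Start from the scale of Lemma 11, and apply Lemma 9 or Lemma 10 repeatedly. This produces an increasing sequence of scales, each of which has $u\ge\delta$ or is balanced.

After finitely many steps, the balance constants are bounded by an absolute constant, and so are the ratios of consecutive scales. By Lemma 7, each balanced scale is then followed within a bounded ratio by a scale with $u\ge c$.

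Hence, for $n\ge n_0(q,\varepsilon)$, there is a scale $s\in[cn,n/400]$ with $u(s)\ge c$. Lemma 4 gives $\mathbb Ee^{-X(s,96s)}\ge c$. Place a cut at scale $s$ along the middle of a rectangle or an annulus, and use (3.1) and Harris's inequality. We obtain

**Theorem 1.** *There are absolute constants $q_0$ and $c>0$ with the following property. Let $q\ge q_0$, $\varepsilon>0$ and $n\ge n_0(q,\varepsilon)$. Let $\Gamma$ be a $\lambda n\times n$ lattice rectangle with $\lambda\ge1$, and let $\Gamma'$ be its $n$-neighbourhood. Then*
$$\mathbb E\,\phi^0_{\Gamma'}(\Gamma\text{ has an open crossing the long way})\ge c^\lambda,$$
$$\mathbb E\,\phi^0_{\Lambda_{2n}\setminus\Lambda_n}(\text{an open circuit surrounds }\Lambda_n)\ge c .$$
*The same bounds hold for dual crossings and circuits under wired boundary conditions.*

An open path from a vertex $x$ to distance $n$ excludes dual circuits in about $\log_2(n/n_0)$ disjoint annuli. For fixed $h$, its probability is at most the product of the wired probabilities that these annuli contain no dual circuit. The factors are independent, and each has mean at most $1-c$. This gives a power-law upper bound. In particular, there is almost surely no infinite cluster, and the infinite-volume measure $\phi$ is unique.

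Conversely, two vertices $x,y$ are joined if $O(\log|x-y|)$ suitable rectangles of bounded aspect ratio are crossed and all edges within $Cn_0$ of $x$ and $y$ are open. FKG gives a power-law lower bound. This proves

**Theorem 2.** *There are absolute constants $\alpha,\alpha'>0$ such that, for $q\ge q_0$, $\varepsilon>0$ and $n=|x-y|\ge n_1(q,\varepsilon)$,*
$$n^{-\alpha'}\le\mathbb E\,\phi(x\leftrightarrow y)\le\mathbb E\,\phi^1_{\Lambda_n(x)}\big(x\leftrightarrow\partial\Lambda_n(x)\big)\le n^{-\alpha}.$$

For integer $q$, the Edwards–Sokal coupling identifies these two expectations, up to the factor $1-1/q$, with the averaged spin correlation and the averaged finite-volume magnetization. This gives (0.1).

## §6. Further comments

The disorder persists at all large scales $s$. By Theorem 1, the quenched probability $e^{-X(s)}$ exceeds $c$ for a set of environments of measure at least $c$. By Lemma 6, it is below $q^{-c}$ on a set of measure at least $\kappa$. So for large $q$, crossing probabilities are not self-averaging.

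The size of $q$ enters only in Lemma 11 and, through Lemma 6, at the end of Lemma 10. There it prevents crossings from being produced by thermal fluctuations alone, which would give no response to the couplings. The resulting $q_0$ is very large. The range $4<q<q_0$, laws that are not self-dual, and the values of the exponents are not reached by this argument.
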